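\documentclass[a4paper]{amsart}
\usepackage[left=35truemm,right=35truemm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hgt}{\operatorname{ht}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title[Strichartz estimates for the biharmonic equation]{Sharp Strichartz estimates for the biharmonic Schr\"odinger equation on the three-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

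\begin{document}

\begin{abstract}
Continuing the study of periodic Strichartz estimates for the propagators $e^{it(-\Delta)^{a/2}}$, we determine the optimal Sobolev exponent in the $L^p_{t,x}$ estimate for $e^{it\Delta^2}$ on $\T^3$, for every $p\ge2$. The estimate holds with an arbitrarily small loss of derivatives up to the scaling-critical exponent $p=14/3$, and in scale-invariant form above it. The critical estimate extends to all polyharmonic propagators on rational three-dimensional tori. The proof rests on a reverse square function estimate for residue classes modulo a prime. As an application, we obtain local well-posedness for fourth order nonlinear Schr\"odinger equations of odd degree at least seven in the full subcritical range.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}

Let $\T=\R/2\pi\Z$. Given $a>0$ and $2\le p<\infty$, the periodic Strichartz problem asks for which $s$ the inequality
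\begin{equation}\label{e:problem}
\bigl\|e^{it(-\Delta)^{\frac a2}}f\bigr\|_{L^p_{t,x}([-1,1]\times\T^d)}\lesssim\|f\|_{H^s(\T^d)}
\end{equation}
is true. A single character and a Dirichlet kernel show that one needs
\begin{equation}\label{e:necessary}
s\ge\max\Bigl\{0,\ \frac d2-\frac{d+a}{p}\Bigr\}.
\end{equation}
The two conditions meet at the critical exponent $p=2(d+a)/d$. For $a=2$ the problem goes back to Zygmund \cite{Zygmund} and Bourgain \cite{Bourgain}. It was solved by Bourgain--Demeter as a consequence of their decoupling theorem.

\begin{thm}[\cite{Bourgain,BD,KV}]\label{t:BD}
Let $a=2$. For $p\le 2(d+2)/d$, the estimate \eqref{e:problem} holds for all $s>0$. For $p>2(d+2)/d$, it holds with $s=\frac d2-\frac{d+2}p$.
\end{thm}

The $\varepsilon$-loss in the first range has since been studied closely; see \cite{DFGGL,LiYung,Wei} for the most recent results.

Much less is known when $a>2$. On the circle, Bulj--Inami--Shiraki \cite{BIS} used a reverse square function estimate for the curve $(\xi,|\xi|^a)$ to settle the case $p=4$ for every $a\ne1$. For other exponents, see \cite{Chen}. Decoupling gives \eqref{e:problem} with any $s>0$ for $p\le2(d+2)/d$. It sees only the curvature of the symbol, so this range does not grow with $a$, whereas the critical exponent does. For polynomial symbols, the circle method gives sharp estimates when $p$ is sufficiently large \cite{HH,HW,CHP}. To our knowledge, the optimal exponent in \eqref{e:problem} has not been determined for all $p$ for any pair $(a,d)$ with $a>2$.

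The purpose of this paper is to do so for $a=4$ and $d=3$, where the critical exponent is $14/3$.

\begin{thm}\label{t:main}
Consider the estimate
\begin{equation}\label{e:main}
\bigl\|e^{it\Delta^2}f\bigr\|_{L^p_{t,x}([-1,1]\times\T^3)}\lesssim\|f\|_{H^s(\T^3)}.
\end{equation}
\begin{enumerate}[(i)]
\item For $2\le p\le\frac{14}3$, it holds for every $s>0$ and fails for every $s<0$.
\item For $\frac{14}3<p<\infty$, it holds if and only if $s\ge\frac32-\frac7p$.
\end{enumerate}
\end{thm}

For comparison, decoupling gives (i) for $p\le10/3$, and expanding the fourth power and using the divisor bound gives it for $p\le4$. The next even exponent is already supercritical. Also, \eqref{e:main} contains an $L^p$ bound for the eigenfunctions of $\Delta$ on $\T^3$, which is the subject of a conjecture of Bourgain \cite{BourgainEig}. For that problem, too, both methods stop at $p=4$.

\subsection{Discrete restriction for radial polynomials}

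The main step is the estimate at $p=14/3$, and we prove it for a wider class of symbols. Let $\langle\cdot,\cdot\rangle$ be a positive definite symmetric bilinear form in three variables whose matrix has integer entries, and put $Q(n)=\langle n,n\rangle$. Let $P$ be a polynomial in one variable with integer coefficients and $\deg P\ge2$. Define
\[
\omega(n):=P(Q(n)),\qquad \gamma(n):=(n,\omega(n))\in\Z^4 .
\]
We write $e(\theta)=e^{2\pi i\theta}$, and $\G=(\R/\Z)^4$ with points $z=(x,t)$.

\begin{thm}\label{t:restriction}
For every $\varepsilon>0$, $N\ge1$ and $c_n\in\C$,
\[
\Bigl\|\sum_{n\in\Z^3\cap[-N,N]^3}c_n\,e(\gamma(n)\cdot z)\Bigr\|_{L^{14/3}(\G)}
\lesssim_{\varepsilon,P,Q}N^\varepsilon\Bigl(\sum_n|c_n|^2\Bigr)^{\frac12}.
\]
\end{thm}

When $\deg P=2$, interpolation with the trivial $L^2$ and $L^\infty$ bounds gives the optimal power of $N$, up to $\varepsilon$, for every $p\ge 2$. This covers $\Delta^2$ on every rational flat three-dimensional torus, as well as the mixed dispersion $\Delta^2+\mu\Delta$ on $\T^3$ with $\mu\in\mathbb Q$. The choice $P(m)=m^{a/2}$ gives \eqref{e:problem} on $\T^3$ for every even $a\ge4$, $p\le14/3$ and $s>0$.

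\begin{rem}
We do not know whether one can take $s=0$ throughout Theorem~\ref{t:main}~(i). For $\deg P\ge3$ we do not expect $14/3$ to be optimal. The proof uses congruences in both variables, and does not apply to irrational tori or to non-polynomial symbols.
\end{rem}

\subsection{The fourth order nonlinear Schr\"odinger equation}

For a positive integer $k$, consider
\begin{equation}\label{e:NLS}
i\partial_tu+\Delta^2u=\pm|u|^{2k}u,\qquad u(0)=f\in H^s(\T^3).
\end{equation}
The scaling-critical regularity is $\frac32-\frac2k$. Theorem~\ref{t:main} and the argument of Burq--G\'erard--Tzvetkov \cite{BGT} give the whole subcritical range when $k\ge3$.

\begin{cor}\label{c:LWP}
Let $k\ge3$. Then \eqref{e:NLS} is locally well-posed in $H^s(\T^3)$ for every $s>\frac32-\frac2k$.
\end{cor}

\subsection{A reverse square function estimate modulo a prime}

We decompose frequencies into residue classes instead of caps. Let $\ell$ be a prime. On each coset of $\ell^{-1}\Z^4$, the part of a solution belonging to one residue class modulo $\ell$ is a constant multiple of a character of $\F_\ell^4$. The following proposition is therefore a reverse square function estimate on such cosets. For a nonempty $A\subset\F_\ell^3$, set
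\[
I(A):=\max_{\xi\in A}\#\{\xi'\in A:Q(\xi-\xi')=0\}.
\]

\begin{prop}\label{p:RSF}
Let $\ell$ be a prime which is sufficiently large in terms of $P$ and $Q$. For every nonempty $A\subset\F_\ell^3$ and $c_\xi\in\C$,
\[
\frac1{\ell^4}\sum_{y\in\F_\ell^4}\Bigl|\sum_{\xi\in A}c_\xi\,e\Bigl(\frac{\gamma(\xi)\cdot y}{\ell}\Bigr)\Bigr|^4
\lesssim(\log2|A|)^2\bigl(|A|^{\frac23}+I(A)\bigr)\Bigl(\sum_{\xi\in A}|c_\xi|^2\Bigr)^2 .
\]
\end{prop}

The exponent $2/3$ cannot be lowered, as one sees from $A=\F_\ell^3$ and $c_\xi=1$.

Here is how the exponent $14/3$ arises. Suppose that a solution $u$ with $\|u\|_2=1$ splits into $K$ residue classes $u_B$ of equal mass, and let $g=\sum_B|u_B|^2$. If $|u|^2>2K$ at a point, then $g>2$ there. If the differences $\gamma(n)-\gamma(n')$ were all distinct, the variance of $g$ would be at most $1/K$. Ignoring $I(A)$ and logarithms, Proposition~\ref{p:RSF} would then give
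\[
K^2\,|\{|u|^2>2K\}|\lesssim K^{\frac23}\int_{\{g>2\}}g^2\lesssim K^{-\frac13},
\]
which is the weak $L^{14/3}$ bound.

Two points need care. First, the classes need not have equal mass, and $I(A)$ can be large. We deal with both by refining one small prime at a time and choosing the primes at random. Second, the differences are far from distinct: pairs with $Q(n)=Q(n')$ can produce the same difference about $N^2$ times. These pairs make up the time average $\bar g$ of $g$. We therefore compare $g$ with $\bar g$ instead of a constant, and prove a variance estimate with the weight $\bar g^{1/3}$ (Lemma~\ref{l:weighted}).

The comparison of square functions at successive scales is a form of the high-low method of Guth--Maldague--Wang \cite{GMW}. It was applied to residue classes on the parabola in \cite{GLY,DFGGL,LiYung}. Averaging finite field estimates over primes appears in the work of Wei \cite{Wei} on the paraboloid, where it is credited to work of Lewko on the squares. Deriving an $L^4$ estimate over a finite field from an incidence bound follows Mockenhaupt--Tao \cite{MT}, and our count is of K\H{o}v\'ari--S\'os--Tur\'an type \cite{KST}. To remove the $\varepsilon$ for $p>14/3$ we adapt the sparse decomposition of Tao \cite{Tao}.

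\subsection*{Notation}
We write $A\lesssim B$ if $A\le CB$. The constant $C$ may always depend on $P$, $Q$ and the fixed exponents, and other dependences are shown by subscripts. For a finite set, $|A|$ or $\#A$ is its cardinality. Integrals without a specified domain are over $\G$, with respect to the Haar probability measure. The distance from $\theta\in\R$ to the nearest integer is $\|\theta\|$. Finally, $D:=2\deg P$ is the degree of $\omega$.

\subsection*{Overview}
Proposition~\ref{p:RSF} is proved in Section~\ref{s:finite} and Theorem~\ref{t:restriction} in Section~\ref{s:restriction}. In Section~\ref{s:periodic} we deduce Theorem~\ref{t:main} and Corollary~\ref{c:LWP}. The Appendix records two classical facts from number theory.

\section{Proof of Proposition~\ref{p:RSF}}\label{s:finite}
\subsection{Lemmas}

Throughout this section $\ell>D^2$ is so large that $Q$ is non-degenerate modulo $\ell$ and $\ell$ does not divide the leading coefficient of $P$. Let $\K$ be the algebraic closure of $\F_\ell$. We use B\'ezout's theorem in the following form: the degrees of the irreducible components of an intersection of pure-dimensional varieties add up to at most the product of the degrees of these varieties \cite[Example~12.3.1]{Fulton}.

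\begin{lem}\label{l:coprime}
Let $h,\nu\in\F_\ell^3$ with $Q(h)\ne0$ and $\nu\ne0$, and let $w,c\in\F_\ell$. Then the polynomials
\[
F(\xi):=\nu\cdot\nabla\omega(\xi)-c,\qquad G(\xi):=\omega(\xi)-\omega(\xi-h)-w
\]
do not both vanish on a surface in $\K^3$.
\end{lem}

\begin{proof}
Put $\theta=Q(h)$. Over $\K$ there are linear coordinates $(\xi_0,\xi_+,\xi_-)$ with $\xi_0=\langle\xi,h\rangle$ and $Q=\xi_0^2/\theta+\xi_+\xi_-$. In these coordinates
\[
G=P(Q)-P(Q-2\xi_0+\theta)-w,\qquad F=P'(Q)(\nu_0\xi_0+\nu_+\xi_++\nu_-\xi_-)-c,
\]
where $(\nu_0,\nu_+,\nu_-)\ne0$.

First, $G$ is nonconstant on each of the irreducible surfaces
\begin{equation}\label{e:surfaces}
\{\xi_0=0\},\quad\{\xi_+=0\},\quad\{\xi_-=0\},\quad\{Q=m\}\ \ (m\in\K).
\end{equation}
On the first, $G+w=P(\xi_+\xi_-)-P(\xi_+\xi_-+\theta)$, and $2\le\deg P<\ell$. On the next two, $G+w=\psi(\xi_0)-\psi(\xi_0-\theta)$, where $\psi(\xi_0)=P(\xi_0^2/\theta)$ has degree $D$. On the last, $G+w=P(m)-P(m+\theta-2\xi_0)$, and $\xi_0$ takes every value in $\K$.

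Suppose that $F$ and $G$ vanish on an irreducible surface $Y$. Then $Y$ is none of the surfaces \eqref{e:surfaces}. Hence $Q$ is nonconstant on $Y$, and none of $\xi_0,\xi_+,\xi_-,P'(Q)$ vanishes identically on $Y$. The connected group of maps $(\xi_0,\xi_+,\xi_-)\mapsto(\xi_0,\lambda\xi_+,\lambda^{-1}\xi_-)$, $\lambda\in\K^\times$, preserves $G$, so it preserves the component $Y$ of $\{G=0\}$. Comparing powers of $\lambda$ in the equation $F=0$, we find that on $Y$
\[
\nu_+\xi_+P'(Q)=\nu_-\xi_-P'(Q)=0,\qquad\nu_0\xi_0P'(Q)=c.
\]
As $Y$ is irreducible, this forces $\nu_+=\nu_-=0$, and then $\nu_0\ne0$ and $c\ne0$. Each of the infinitely many values $m$ of $Q$ on $Y$ thus satisfies
\[
P(m)-P\Bigl(m+\theta-\frac{2c}{\nu_0P'(m)}\Bigr)=w.
\]
This must be an identity of rational functions. But the left-hand side has a pole at every root of the nonconstant polynomial $P'$, a contradiction.
\end{proof}

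For $A\subset\F_\ell^3$ and $v=(h,w)\in\F_\ell^3\times\F_\ell$, define
\[
A_v:=\{\xi\in A:\ \xi-h\in A,\ \omega(\xi)-\omega(\xi-h)=w\}.
\]

\begin{lem}\label{l:energy}
For every nonempty $A\subset\F_\ell^3$ we have $\sum_v|A_v|^2\lesssim(|A|^{2/3}+I(A))|A|^2$.
\end{lem}

\begin{proof}
Write $K=|A|$ and $I=I(A)$. The sum of $|A_v|$ over the $v$ with $Q(h)=0$ is at most $KI$, so these $v$ contribute at most $K^2I$. Let $R_0=C_0(K^{2/3}+I)$, where $C_0$ is large in terms of $D$. Since $\sum_v|A_v|=K^2$, the $v$ with $|A_v|<R_0$ contribute at most $R_0K^2$. For $R_0\le R\le K$, set
\[
V_R:=\{v=(h,w):Q(h)\ne0,\ R\le|A_v|<2R\}.
\]
It suffices to prove
\begin{equation}\label{e:VR}
|V_R|\lesssim(K/R)^4,
\end{equation}
because the sum of $R^2(K/R)^4$ over $R=2^jR_0$, $j\ge0$, is $O(K^{8/3})$. Call $v\in V_R$ \emph{degenerate} if some affine plane in $\F_\ell^3$ contains $\nabla\omega(\xi)$ for at least half of the $\xi\in A_v$.

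\medskip
\noindent\textbf{Non-degenerate $v$.}
Choosing points one at a time, we find at least $(R/2)^4$ quadruples $(\xi^1,\dots,\xi^4)\in A_v^4$ for which the vectors $\nabla\omega(\xi^j)$ are affinely independent. Put $\zeta^j=\xi^j-h\in A$. Then $v$ solves the system
\[
\omega(\zeta^j+h)-\omega(\zeta^j)-w=0,\qquad j=1,\dots,4,
\]
in the unknowns $(h,w)$. The Jacobian matrix at $v$ has rows $(\nabla\omega(\xi^j),-1)$, so it is invertible and $v$ is an isolated solution. For each $(\zeta^1,\dots,\zeta^4)\in A^4$ there are at most $D^4$ isolated solutions. The number of non-degenerate $v$ is therefore at most $D^4K^4(R/2)^{-4}$.

\medskip
\noindent\textbf{Degenerate $v$.}
Call an irreducible curve in $\K^3$ \emph{rich} if it has degree at most $D^2$ and contains at least $R/(2D^2)$ points of $A$. Two distinct rich curves share at most $D^4$ points. If there were $J=\lceil4D^2K/R\rceil$ rich curves, their union would contain at least $2K-D^4J^2$ points of $A$. This exceeds $K$ when $C_0$ is large, as $J^2\lesssim C_0^{-2}K^{2/3}$. So there are $O(K/R)$ rich curves.

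Let $v=(h,w)$ be degenerate. At least $R/2$ points of $A_v$ lie in a set $\{F=G=0\}$ as in Lemma~\ref{l:coprime}. By that lemma and B\'ezout's theorem, this set is a union of irreducible curves of total degree at most $D^2$. One of them, $\Gamma_v$, contains at least $R/(2D^2)$ points of $A_v$. Both $\Gamma_v$ and $\Gamma_v-h$ are then rich. It remains to show that the pair $(\Gamma_v,\Gamma_v-h)$ determines $v$, for this bounds the number of degenerate $v$ by $O((K/R)^2)$ and proves \eqref{e:VR}.

Suppose that $v'=(h',w')$ gives the same pair. Put $\tau=h-h'$ and $\Gamma=\Gamma_v-h$. Then $\Gamma+\tau=\Gamma$. Subtracting the two equations $G=0$ at the point $\zeta+h$, we get
\begin{equation}\label{e:tau}
\omega(\zeta+\tau)-\omega(\zeta)=w-w'\qquad(\zeta\in\Gamma).
\end{equation}
If $\tau=0$, then $v=v'$. Otherwise $\Gamma$ contains $\ell>D^2$ collinear points, so it is a line $\zeta+\K\tau$. By \eqref{e:tau}, the polynomial $\lambda\mapsto\omega(\zeta+\lambda\tau)$, of degree at most $D<\ell$, has constant first difference. It therefore has degree at most one. Its coefficient of $\lambda^D$ is a nonzero multiple of $Q(\tau)^{D/2}$, whence $Q(\tau)=0$. But then $\Gamma$ contains at most $I<R/(2D^2)$ points of $A$, and is not rich.
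\end{proof}

\subsection{Proof of Proposition~\ref{p:RSF}}

\begin{proof}
By orthogonality, the left-hand side equals $\sum_v|\sum_{\xi\in A_v}c_\xi\overline{c_{\xi-h}}|^2$. Normalize $\max|c_\xi|=1$, and let $A^{j}=\{\xi:2^{-j-1}<|c_\xi|\le2^{-j}\}$ for $0\le j\le\log_2|A|$. The remaining coefficients contribute at most $1\le\|c\|_{\ell^2}$ to the exponential sum at every point. By Lemma~\ref{l:energy} applied to $A^j$, the normalized $L^4$ norm of the sum over $A^j$ is
\[
\lesssim2^{-j}\bigl(|A|^{\frac23}+I(A)\bigr)^{\frac14}|A^j|^{\frac12}\lesssim\bigl(|A|^{\frac23}+I(A)\bigr)^{\frac14}\|c\|_{\ell^2(A^j)}.
\]
We sum in $j$ using the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem~\ref{t:restriction}}\label{s:restriction}

Choose $m_0$ so that $P$ is injective on $[m_0,\infty)$. Only $O(1)$ frequencies have $Q(n)<m_0$, so we may restrict to
\[
\Lambda_N:=\{n\in\Z^3\cap[-N,N]^3:Q(n)\ge m_0\}.
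\]
Fix $\eta\in(0,1)$, assume that $N$ is large in terms of $\eta$, and set
\[
L:=N^\eta,\qquad T:=\lceil2/\eta\rceil .
\]
In this section $A\lessapprox B$ means that $A\lesssim_{\eta,\varepsilon}N^\varepsilon B$ for every $\varepsilon>0$. Since $T$ depends only on $\eta$, such inequalities may be iterated $T$ times. We shall prove the following.

\begin{prop}\label{p:subset}
Every nonempty $S\subset\Lambda_N$ has a subset $S'$ with $|S'|\gtrapprox|S|$ such that, whenever $|c_n|\le1$,
\[
\int\Bigl|\sum_{n\in S'}c_n\,e(\gamma(n)\cdot z)\Bigr|^{\frac{14}3}dz\lessapprox L^2|S|^{\frac73}.
\]
\end{prop}

\subsection{Choice of the primes}

Given distinct primes $\ell_1,\dots,\ell_T\in(L,2L]$, put $q_0=1$ and $q_i=\ell_1\cdots\ell_i$. For $n\in S$ and $0\le i\le T$, define the \emph{cells} of level $i$ and of types $0$ and $1$ by
\[
\cC^0_i(n):=\{n'\in S:n'\equiv n\bmod q_i\},\qquad
\cC^1_i(n):=\{n'\in\cC_i^0(n):Q(n')=Q(n)\}.
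\]
The cells of a given level and type partition $S$. Since $q_T>N^2>2N$, the cells of level $T$ are single points.

\begin{lem}\label{l:regular}
One can choose the primes, a set $S'\subset S$ with $|S'|\gtrapprox|S|$, and powers of two $b^j_0\ge\dots\ge b^j_T=1$ for $j\in\{0,1\}$, so that the following hold for all $n\in S'$.
\begin{enumerate}[(a)]
\item $b_i^j/2<|\cC_i^j(n)|\le b_i^j$ for $0\le i\le T$.
\item $K_i^j:=b_i^j/b_{i+1}^j\lessapprox L^3$ for $0\le i<T$.
\item For $0\le i<T$, the image $A$ of $S'\cap\cC_i^j(n)$ in $\F_{\ell_{i+1}}^3$ satisfies $|A|\le2K_i^j$ and $I(A)\lessapprox(K_i^j)^{2/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the primes successively, uniformly at random and without repetition. Let
\[
\rho_i^j(n):=\frac{\#\{n'\in\cC_i^j(n)\setminus\{n\}:\ \ell_{i+1}\mid Q(n-n')\}}{|\cC_i^j(n)|}.
\]
For $n'\ne n$, the number $Q(n-n')$ is a positive integer of size $O(N^2)$, so it has $O_\eta(1)$ prime factors larger than $L$. The cell $\cC_i^j(n)$ depends only on $\ell_1,\dots,\ell_i$, and there are $\gtrsim L/\log L$ choices for $\ell_{i+1}$. The expectation of $\rho_i^j(n)$ is therefore $O_\eta(L^{-1}\log N)$. Fix primes for which $\sum_{n,i,j}\rho_i^j(n)$ is at most its expectation. Then at least half of the $n\in S$ satisfy
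\begin{equation}\label{e:rho}
\rho_i^j(n)\lesssim_\eta L^{-1}\log N\quad\text{for all }i,j.
\end{equation}
Sort these $n$ by the dyadic sizes of their $2T+2$ cells, and let $S'$ be the largest of the resulting $O_\eta((\log N)^{2T+2})$ groups. This gives (a).

At most $2|S|/b_i^j$ cells of level $i$ and type $j$ meet $S'$. Each splits into at most $(2L)^3$ cells of level $i+1$, and each of those contains at most $b_{i+1}^j$ points of $S'$. Hence $|S'|\le16L^3|S|/K_i^j$, which is (b).

By the Chinese remainder theorem, the points of $A$ correspond to the cells of level $i+1$ and type $j$ that lie in $\cC_i^j(n)$ and meet $S'$. Each such cell has more than $b_{i+1}^j/2$ elements, so $|A|\le2K_i^j$. Let $\xi\in A$ be the image of $\tilde n\in S'\cap\cC_i^j(n)$. If $Q(\xi-\xi')=0$, then $\ell_{i+1}\mid Q(\tilde n-n')$ for every $n'$ in the cell corresponding to $\xi'$. By \eqref{e:rho} and (b), the number of such $\xi'\in A$ is at most
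\[
\frac{2\bigl(1+\rho_i^j(\tilde n)b_i^j\bigr)}{b_{i+1}^j}\lessapprox1+\frac{K_i^j}{L}\lessapprox(K_i^j)^{\frac23}.\qedhere
\]
\end{proof}

We fix these choices and abbreviate $b_i=b_i^0$ and $\beta_i=b_i^1$. Note that $|S|\le b_0<2|S|$.

\subsection{Square functions}

Fix coefficients with $|c_n|\le1$, and let $S'_m=\{n\in S':Q(n)=m\}$. For $X,X'\subset S'$ define
\[
u_X(z):=\sum_{n\in X}c_ne(\gamma(n)\cdot z),\qquad
g_i[X,X']:=\sum_Bu_{X\cap B}\,\overline{u_{X'\cap B}},\qquad g_i[X]:=g_i[X,X],
\]
where $B$ runs over the residue classes of $\Z^3$ modulo $q_i$. The function $g_{i+1}[X]$ is invariant under translation by $\ell_{i+1}^{-1}\Z^4$, and $g_T[X]$ is the constant $\sum_{n\in X}|c_n|^2\le|X|$.

\begin{lem}\label{l:step}
Let $0\le i<T$. Suppose that either $X=S'$ and $K=b_i/b_{i+1}$, or $X\subset S'_m$ for some $m$ and $K=\beta_i/\beta_{i+1}$. Then
\begin{equation}\label{e:CS}
g_i[X]\le2K\,g_{i+1}[X].
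\end{equation}
Moreover, for every measurable $\Omega\subset\G$ invariant under translation by $\ell_{i+1}^{-1}\Z^4$,
\begin{equation}\label{e:step}
\int_\Omega g_i[X]^{\frac73}\lessapprox K\int_\Omega g_{i+1}[X]^{\frac73}.
\end{equation}
\end{lem}

\begin{proof}
Write $\ell=\ell_{i+1}$, and let $B$ be a class modulo $q_i$ meeting $X$. Split $X\cap B$ into the sets $X_\xi$ of elements congruent to $\xi$ modulo $\ell$, where $\xi$ ranges over a set $A$ as in Lemma~\ref{l:regular}~(c). Put $\Sigma_B=\sum_{\xi}|u_{X_\xi}|^2$, so that $g_{i+1}[X]=\sum_B\Sigma_B$. For $y\in\F_\ell^4$,
\[
u_{X\cap B}(z+y/\ell)=\sum_{\xi\in A}u_{X_\xi}(z)\,e(\gamma(\xi)\cdot y/\ell).
\]
The Cauchy--Schwarz inequality gives $|u_{X\cap B}(z+y/\ell)|^2\le2K\Sigma_B(z)$, and \eqref{e:CS} follows. Combining this pointwise bound with Proposition~\ref{p:RSF}, we obtain
\[
\ell^{-4}\sum_y|u_{X\cap B}(z+y/\ell)|^{\frac{14}3}\lessapprox\bigl(K\Sigma_B(z)\bigr)^{\frac13}K^{\frac23}\Sigma_B(z)^2=K\,\Sigma_B(z)^{\frac73}.
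\]
Minkowski's inequality in $L^{7/3}(\F_\ell^4)$, applied to the sum over $B$, now yields
\[
\ell^{-4}\sum_yg_i[X](z+y/\ell)^{\frac73}\lessapprox K\,g_{i+1}[X](z)^{\frac73}.
\]
Integrating over $z\in\Omega$ gives \eqref{e:step}.
\end{proof}

\subsection{Frequencies on one ellipsoid}

Let $X\subset S'_m$ and $X'\subset S'_{m'}$, where $m=m'$ is allowed. Then
\begin{equation}\label{e:expand}
g_i[X,X'](x,t)=e\bigl((P(m)-P(m'))t\bigr)\sum_{\substack{n\in X,\ n'\in X'\\ n\equiv n'\bmod q_i}}c_n\overline{c_{n'}}\,e((n-n')\cdot x).
\end{equation}
The sum has at most $|X|\beta_i$ terms. If $n-n'=h\ne0$, then $Q(n)=m$ and $2\langle n,h\rangle=m-m'+Q(h)$. By Lemma~\ref{l:ellipse}, each such $h$ occurs $\lessapprox1$ times. Parseval's identity therefore gives
\begin{equation}\label{e:variance}
\int\Bigl|g_i[X,X']-\sum_{n\in X\cap X'}|c_n|^2\Bigr|^2\lessapprox|X|\,\beta_i .
\end{equation}

\begin{lem}\label{l:sphere}
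Let $X\subset S'_m$ and $\sigma\ge|X|$. For $0\le i\le T$,
\[
\Psi_i:=\int_{\{g_i[X]>2\sigma\}}g_i[X]^{\frac73}\lessapprox L\,\sigma^{\frac43}\beta_i .
\]
\end{lem}

\begin{proof}
We have $\Psi_T=0$. Let $i<T$ and $K=\beta_i/\beta_{i+1}$. By \eqref{e:step}, the set $\{g_{i+1}[X]>2\sigma\}$ contributes $\lessapprox K\Psi_{i+1}$ to $\Psi_i$. On the rest of the domain, $2\sigma<g_i[X]\le4K\sigma$ by \eqref{e:CS}, and hence
\[
g_i[X]^{\frac73}\le4(4K\sigma)^{\frac13}\Bigl(g_i[X]-\sum_{n\in X}|c_n|^2\Bigr)^2 .
\]
By \eqref{e:variance} and $K^{1/3}\lessapprox L$, this part contributes $\lessapprox L\sigma^{4/3}\beta_i$. Thus
\[
\frac{\Psi_i}{\beta_i}\lessapprox\frac{\Psi_{i+1}}{\beta_{i+1}}+L\sigma^{\frac43},
\]
and we iterate.
\end{proof}

From now on write $g_i=g_i[S']$. Since $P$ is injective on $[m_0,\infty)$, the time average of $g_i$ is
\[
\bar g_i:=\sum_mg_i[S'_m].
\]
At most $2b_0/\beta_0$ of the sets $S'_m$ are nonempty, and each has at most $\beta_0$ elements. Let $H_i=\sum_mg_i[S'_m]\,1_{\{g_i[S'_m]>2\beta_0\}}$. Lemma~\ref{l:sphere} with $\sigma=\beta_0$ and the triangle inequality in $L^{7/3}$ give
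\begin{equation}\label{e:gbar}
\bar g_i\le4b_0+H_i,\qquad
\int H_i^{\frac73}\lessapprox\Bigl(\frac{b_0}{\beta_0}\Bigr)^{\frac73}L\beta_0^{\frac43}\beta_i=L\,b_0^{\frac73}\,\frac{\beta_i}{\beta_0}.
\end{equation}

\subsection{A weighted variance estimate}

\begin{lem}\label{l:weighted}
For $0\le i<T$,
\[
\int(g_i-\bar g_i)^2\,\bar g_{i+1}^{\frac13}\lessapprox L\,b_0^{\frac43}\,b_i .
\]
\end{lem}

\begin{proof}
We have $g_i-\bar g_i=\sum_{m\ne m'}G_{mm'}$, where $G_{mm'}=g_i[S'_m,S'_{m'}]$. By \eqref{e:expand}, $G_{mm'}$ has the single time frequency $w=P(m)-P(m')\ne0$. Given $w$, the difference $m-m'$ must divide $w$. Once this difference is fixed, $m'$ is a root of a nonconstant polynomial of bounded degree, because $\deg P\ge2$. So each $w$ comes from $\lessapprox1$ pairs $(m,m')$. As $\bar g_{i+1}$ does not depend on $t$, Parseval's identity in $t$ gives
\begin{equation}\label{e:time}
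\int(g_i-\bar g_i)^2\,\bar g_{i+1}^{\frac13}\lessapprox\sum_{m\ne m'}\int|G_{mm'}|^2\,\bar g_{i+1}^{\frac13}.
\end{equation}

Fix $m\ne m'$. Let $X$ be the set of points of $S'_m$ that are congruent modulo $q_i$ to a point of $S'_{m'}$, and define $X'\subset S'_{m'}$ symmetrically. Then $G:=G_{mm'}=g_i[X,X']$. Put $\sigma=\sigma_{mm'}=|X|+|X'|\le2\beta_0$. By \eqref{e:variance},
\begin{equation}\label{e:G2}
\int|G|^2\lessapprox\sigma\beta_i .
\end{equation}
Also $|G|\le\max\{g_i[X],g_i[X']\}$ by the Cauchy--Schwarz inequality. We use \eqref{e:G2} where $|G|\le2\sigma$, and Lemma~\ref{l:sphere} for $X$ and $X'$ where $|G|>2\sigma$. The result is
\[
\int|G|^{\frac73}\lessapprox L\sigma^{\frac43}\beta_i .
\]
H\"older's inequality and \eqref{e:gbar} then give
\[
\int|G|^2H_{i+1}^{\frac13}\lessapprox\bigl(L\sigma^{\frac43}\beta_i\bigr)^{\frac67}\Bigl(Lb_0^{\frac73}\frac{\beta_{i+1}}{\beta_0}\Bigr)^{\frac17}\lesssim L\,b_0^{\frac13}\sigma\beta_i,
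\]
where the last step uses $\sigma\le2\beta_0$ and $\beta_{i+1}\le\beta_i$. Together with \eqref{e:gbar} and \eqref{e:G2}, this shows that the $(m,m')$ term of \eqref{e:time} is $\lessapprox Lb_0^{1/3}\sigma_{mm'}\beta_i$.

Finally, by Lemma~\ref{l:regular}~(a), the cell $\cC_i^0(n)$ of a point $n\in S'$ meets at most $2b_i/\beta_i$ of the sets $S'_{m'}$. Hence $\sum_{m\ne m'}\sigma_{mm'}\le4b_0b_i/\beta_i$, and the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{p:subset}]
Let
\[
\Phi_i:=\int_{\{g_i>2\bar g_i\}}g_i^{\frac73}.
\]
Since $g_T=\bar g_T$, we have $\Phi_T=0$. Let $i<T$ and $K=b_i/b_{i+1}$. The set $\{g_{i+1}>2\bar g_{i+1}\}$ is invariant under $\ell_{i+1}^{-1}\Z^4$, so by \eqref{e:step} it contributes $\lessapprox K\Phi_{i+1}$ to $\Phi_i$. On the rest of the domain we have both $g_i\le2(g_i-\bar g_i)$ and, by \eqref{e:CS}, $g_i\le4K\bar g_{i+1}$. There,
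\[
g_i^{\frac73}\lesssim K^{\frac13}(g_i-\bar g_i)^2\,\bar g_{i+1}^{\frac13}.
\]
Lemma~\ref{l:weighted} and $K^{1/3}\lessapprox L$ now give
\[
\frac{\Phi_i}{b_i}\lessapprox\frac{\Phi_{i+1}}{b_{i+1}}+L^2b_0^{\frac43}.
\]
Iterating, we get $\Phi_0\lessapprox L^2b_0^{7/3}$. Since $g_0=|u_{S'}|^2$, we conclude from \eqref{e:gbar} that
\[
\int|u_{S'}|^{\frac{14}3}\le\Phi_0+\int(2\bar g_0)^{\frac73}\lessapprox L^2b_0^{\frac73}\lesssim L^2|S|^{\frac73}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:restriction}]
Apply Proposition~\ref{p:subset} to $S$, then to $S\setminus S'$, and so on. Each step removes a proportion $\gtrapprox1$ of what remains, so $S$ is exhausted after $\lessapprox1$ steps. By the triangle inequality,
\[
\Bigl\|\sum_{n\in S}c_ne(\gamma(n)\cdot z)\Bigr\|_{L^{14/3}}\lessapprox L^{\frac37}|S|^{\frac12}\max_{n\in S}|c_n|
\]
for every $S\subset\Lambda_N$. Now let $\|c\|_{\ell^2}=1$. The coefficients of modulus at most $N^{-3}$ contribute $O(1)$. The others fall into $O(\log N)$ sets on which $|c_n|$ is constant up to a factor $2$, and each of these sets contributes $\lessapprox L^{3/7}=N^{3\eta/7}$. Since $\eta$ is arbitrary, the theorem follows.
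\end{proof}

\section{Proof of the periodic Strichartz estimate}\label{s:periodic}

In this section $\omega(n)=|n|^4$ and $N$ is a positive integer. If $\widehat f$ is supported in $[-N,N]^3$, then after dividing $x$ and $t$ by $2\pi$ the solution $e^{it\Delta^2}f$ becomes
\begin{equation}\label{e:u}
u(z)=\sum_{n\in\Z^3\cap[-N,N]^3}c_ne(\gamma(n)\cdot z),\qquad\|c\|_{\ell^2}\sim\|f\|_{L^2}.
\end{equation}

\subsection{Sufficiency}

The estimate in Theorem~\ref{t:main}~(i) follows from Theorem~\ref{t:restriction}, H\"older's inequality and summation over dyadic $N$. For (ii), by the Littlewood--Paley inequality on $\T^3$ and Minkowski's inequality, it is enough to show
\begin{equation}\label{e:scale}
\|u\|_{L^p(\G)}\lesssim N^{\frac32-\frac7p}\|c\|_{\ell^2},\qquad\tfrac{14}3<p<\infty.
\end{equation}

For $y\in\R^4$ let $\delta_Ny=(y_1/N,y_2/N,y_3/N,y_4/N^4)$. For $z\in\G$ let $|z|_N$ be the least value of $|y|_\infty$ with $\delta_Ny\equiv z\bmod\Z^4$. A set $Z\subset\G$ is \emph{$N$-separated} if $|z-z'|_N\ge1$ for distinct $z,z'\in Z$. Put
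\[
\cK_N(z):=(2N+1)^{-3}\sum_{n\in\Z^3\cap[-N,N]^3}e(\gamma(n)\cdot z),
\]
and let $\cN_N(Z)$ be the operator norm of the matrix $(\cK_N(z-z'))_{z,z'\in Z}$. By the $TT^*$ identity, it is the best constant in
\begin{equation}\label{e:TT}
\sum_{z\in Z}|u(z)|^2\le\cN_N(Z)\,(2N+1)^3\|c\|_{\ell^2}^2 .
\end{equation}
In particular $\cN_N$ is subadditive and translation invariant.

Any $u$ as in \eqref{e:u} satisfies $u=u*W$ for a kernel with $|W(z)|\lesssim N^7(1+|z|_N)^{-5}$. By Jensen's inequality, $\sum_{z\in Z}|u(z)|^{14/3}\lesssim N^7\int|u|^{14/3}$ for $N$-separated $Z$. Theorem~\ref{t:restriction} and H\"older's inequality therefore give
\begin{equation}\label{e:Neps}
\cN_N(Z)\lesssim_\varepsilon N^\varepsilon|Z|^{\frac47}\qquad\text{for $N$-separated $Z$}.
\end{equation}
We shall replace $N^\varepsilon$ by $|Z|^\varepsilon$. Define the \emph{height} of $z\in\G$ by
\[
\hgt(z):=\min\bigl\{q\,(1+|z-r|_N):\ q\in\Z_{\ge1},\ r\in q^{-1}\Z^4\bigr\}.
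\]
Then $\hgt(0)=1$, $\hgt(-z)=\hgt(z)$ and $\hgt(z+z')\le\hgt(z)\hgt(z')$.

\begin{lem}\label{l:decay}
There is an absolute constant $C_1\ge1$ such that, for $R\ge2$, the inequality $|\cK_N(z)|\ge1/R$ implies $\hgt(z)\le R^{C_1}$.
\end{lem}

\begin{proof}
If $N<R$, use $\hgt(z)\le1+N^4$. Otherwise, for some $(n_2,n_3)$ and some choice of sign, the sum of $e(\gamma(n)\cdot z)$ over $1\le\pm n_1\le N$ has modulus at least $N/(2R)$. As a polynomial in $n_1$, the phase has linear coefficient $x_1$ and quartic coefficient $t$. By Lemma~\ref{l:Weyl}, there is $q_1\le R^{O(1)}$ with $\|q_1x_1\|\le R^{O(1)}N^{-1}$ and $\|q_1t\|\le R^{O(1)}N^{-4}$. We obtain $q_2$ and $q_3$ in the same way, and take $q=q_1q_2q_3$.
\end{proof}

The next lemma moves a set of small height to a lower frequency scale.

\begin{lem}\label{l:cluster}
Let $Z$ be $N$-separated. Suppose that $|Z|\le H$ and $\hgt(z)\le H$ for all $z\in Z$. Then $\cN_N(Z)\lesssim_\varepsilon H^\varepsilon|Z|^{4/7}$.
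\end{lem}

\begin{proof}
We may assume that $Z$ is nonempty. Let $M=\lceil4H^4\rceil$. If $N\le M$, use \eqref{e:Neps}. Otherwise write each $z\in Z$ as $z=r_z+\delta_Ny_z$, where $r_z$ has denominator at most $H$ and $|y_z|_\infty\le H$. Set $z^*=r_z+\delta_My_z$.

The points $z^*$ are distinct and form an $M$-separated set $Z^*$. To see this, take $z\ne z'$. If $r_z\ne r_{z'}$ in $\G$, then $z^*$ and $z'^*$ differ by at least $H^{-2}-2H/M\ge1/M$ in some coordinate. If $r_z=r_{z'}$, then $|z^*-z'^*|_M=|y_z-y_{z'}|_\infty\ge1$.

Let $r\in q^{-1}\Z^4$ and $N'\ge q$. Splitting the sum into residue classes modulo $q$ and comparing each part with an integral, we have
\[
\cK_{N'}(r+\delta_{N'}y)=\Bigl(\frac1{q^3}\sum_{n\bmod q}e(\gamma(n)\cdot r)\Bigr)\Bigl(\frac18\int_{[-1,1]^3}e(\gamma(\xi)\cdot y)\,d\xi\Bigr)+O\Bigl(\frac{q(1+|y|_\infty)}{N'}\Bigr).
\]
The main term does not depend on $N'$. Apply this with $N'=N$ and $N'=M$, and with $r=r_z-r_{z'}$, $y=y_z-y_{z'}$, $q\le H^2$. We find $\cK_N(z-z')=\cK_M(z^*-z'^*)+O(1/H)$. Since $|Z|\le H$, it follows that $\cN_N(Z)\le\cN_M(Z^*)+O(1)$. Now use \eqref{e:Neps} at scale $M$.
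\end{proof}

\begin{lem}\label{l:uniform}
For every $N$-separated $Z$ we have $\cN_N(Z)\lesssim_\varepsilon|Z|^{4/7+\varepsilon}$.
\end{lem}

\begin{proof}
Let $R=|Z|\ge2$, and let $J$ be a large integer. Given a nonempty $Y\subset Z$, pick $z_0\in Y$ and consider
\[
Y_j=\{z\in Y:\hgt(z-z_0)\le R^{C_1j}\},\qquad0\le j\le J.
\]
As $1\le|Y_0|\le|Y_J|\le R$, some $j<J$ has $|Y_{j+1}|\le R^{1/J}|Y_j|$. Call $Y_j$ a cluster, delete $Y_{j+1}$ from $Y$, and repeat until nothing is left. The union $Y'$ of the clusters contains a proportion at least $R^{-1/J}$ of the original set $Y$.

If $z$ and $z'$ lie in different clusters, then $\hgt(z-z')>R^{C_1}$ by submultiplicativity, so $|\cK_N(z-z')|<1/R$. Hence $\cN_N(Y')$ is at most $1$ plus the largest value of $\cN_N$ on a cluster. After a translation, Lemma~\ref{l:cluster} applies to each cluster with $H=R^{C_1J}$. Taking the $\varepsilon$ of that lemma to be $1/(C_1J^2)$, we get $\cN_N(Y')\lesssim_JR^{4/7+1/J}$.

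Repeated use of this construction partitions $Z$ into $O(R^{1/J}\log R)$ sets of the form $Y'$. Subadditivity completes the proof, since $J$ is arbitrary.
\end{proof}

\begin{proof}[Proof of \eqref{e:scale}]
Let $\|c\|_{\ell^2}=1$ and $z_0\in\G$. The set $z_0+\delta_N\Z^4\subset\G$ is $N$-separated and has $N^7$ points. List the values of $|u|$ on it as $u_1\ge u_2\ge\cdots$. Apply \eqref{e:TT} and Lemma~\ref{l:uniform} to the first $R$ points. This gives $Ru_R^2\lesssim_\varepsilon N^3R^{4/7+\varepsilon}$, that is,
\[
u_R\lesssim_\varepsilon N^{\frac32}R^{-\frac3{14}+\frac\varepsilon2}.
\]
For $p>14/3$ and small $\varepsilon$, it follows that $\sum_Ru_R^p\lesssim N^{3p/2}$. Averaging over $z_0$, we obtain $N^7\int|u|^p\lesssim N^{3p/2}$.
\end{proof}

\subsection{Necessity}

Taking $f(x)=e^{in\cdot x}$ with $|n|\to\infty$ in \eqref{e:main} shows that $s\ge0$. Next let $f(x)=\sum_{|n|\le N}e^{in\cdot x}$. For a small absolute constant $c>0$, we have $|e^{it\Delta^2}f(x)|\gtrsim N^3$ when $|x|\le c/N$ and $|t|\le c/N^4$. Thus \eqref{e:main} implies $N^{3-7/p}\lesssim N^{s+3/2}$, and $s\ge\frac32-\frac7p$. This completes the proof of Theorem~\ref{t:main}.

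\subsection{Local well-posedness}

\begin{proof}[Proof of Corollary~\ref{c:LWP}]
Choose $p>2k\ge6$ with $s>\frac32-\frac4p$. By Theorem~\ref{t:main}~(ii), Bernstein's inequality in $x$ and summation over dyadic frequencies,
\[
\|e^{it\Delta^2}f\|_{L^p_tL^\infty_x([-1,1]\times\T^3)}\lesssim\|f\|_{H^s}.
\]
For $0<\tau\le1/2$ let $X_\tau=C([-\tau,\tau];H^s)\cap L^p([-\tau,\tau];L^\infty)$. By Minkowski's inequality, the Duhamel integral maps $L^1([-\tau,\tau];H^s)$ to $X_\tau$ with norm $O(1)$. The product estimate $\|fg\|_{H^s}\lesssim\|f\|_{L^\infty}\|g\|_{H^s}+\|f\|_{H^s}\|g\|_{L^\infty}$ and H\"older's inequality in time give
\[
\bigl\||u|^{2k}u-|v|^{2k}v\bigr\|_{L^1_tH^s_x}\lesssim\tau^{1-\frac{2k}p}\bigl(\|u\|_{X_\tau}+\|v\|_{X_\tau}\bigr)^{2k}\|u-v\|_{X_\tau}.
\]
For $\tau$ small in terms of $\|f\|_{H^s}$, the Duhamel map is therefore a contraction on a ball of $X_\tau$. This gives existence, and the same estimate gives uniqueness in $X_\tau$ and locally Lipschitz dependence on $f$.
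\end{proof}

\appendix
\section{Lattice points on ellipses and Weyl's inequality}

The first lemma is well known; see for instance \cite{BR} for the sphere. We include the short proof.

\begin{lem}\label{l:ellipse}
Let $h\in\Z^3$ with $0<|h|_\infty\le2N$, and let $m,b\in\R$. Then
\[
\#\{n\in\Z^3\cap[-N,N]^3:\ Q(n)=m,\ \langle n,h\rangle=b\}\lesssim_\varepsilon N^\varepsilon .
\]
\end{lem}

\begin{proof}
Choose nonzero $h_1,h_2\in\Z^3$ of size $O(N^{O(1)})$ so that $h,h_1,h_2$ are pairwise orthogonal for $\langle\cdot,\cdot\rangle$. Expanding $n$ in this basis, we see that the integers $X=Q(h_2)\langle n,h_1\rangle$ and $Y=\langle n,h_2\rangle$ determine $n$ and satisfy
\[
X^2+Q(h_1)Q(h_2)Y^2=M:=Q(h_1)Q(h_2)^2\bigl(m-b^2/Q(h)\bigr).
\]
If there is a solution, then $M$ is a nonnegative integer of size $O(N^{O(1)})$. For $M=0$ there is only one. For $M>0$, each solution gives an algebraic integer of norm $M$ in a fixed imaginary quadratic field. Such a field has at most six units, and the number of its ideals of norm $M$ is at most the number of divisors of $M$. The divisor bound finishes the proof.
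\end{proof}

The second lemma is Weyl's inequality in the form given by \cite[Proposition~4.3]{GT}, rewritten in terms of the ordinary coefficients of the polynomial.

\begin{lem}\label{l:Weyl}
There is an absolute constant $C$ with the following property. Let $0<\delta\le1/4$ and $\alpha_1,\dots,\alpha_4\in\R$, and suppose that
\[
\Bigl|\sum_{n=1}^Ne(\alpha_1n+\dots+\alpha_4n^4)\Bigr|\ge\delta N .
\]
Then there is an integer $1\le q\le\delta^{-C}$ with $\|q\alpha_j\|\le\delta^{-C}N^{-j}$ for $1\le j\le4$.
\end{lem}

\end{document}
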